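\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\title{The sharp threshold for absolute continuity of local minimizers of the interaction energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local minimizers of the interaction energy in $\R^N$ are known to have a density when the repulsion at the origin is of order $|x|^{2s-N}$ with $0<s\le1$, that is, Newtonian or stronger. We show that the true threshold is $s=3/2$. For $1<s\le 3/2$, every local minimizer is absolutely continuous and is concentrated on the interior of its support. Its density is locally in $L^{1/(2s-2)}$, and in $L\log L$ when $s=3/2$. For $s>3/2$, minimizers can be singular. The potential function solves an obstacle problem of order $2s>2$, which has no comparison principle. We use instead that the square root of the solution is subharmonic up to a constant.
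\end{abstract}

\section{Introduction}

Let $N\ge2$. The interaction energy of a Borel probability measure $\mu$ on $\R^N$ and its potential function are
\[
E[\mu]=\frac12\iint W(x-y)\,d\mu(x)\,d\mu(y),\qquad \psi=W*\mu .
\]
Our standing assumption on the interaction potential is
\begin{enumerate}
\item[(H1)] $W:\R^N\to[0,+\infty]$ is even, locally integrable, and continuous as a function with extended values.
\end{enumerate}
We are interested in potentials that repel at short range like the Riesz kernel
\begin{equation}\label{eq:V}
V_s(x)=-\frac{|x|^b}{b},\qquad b=2s-N ,
\end{equation}
where $|x|^0/0$ means $\log|x|$. This kernel is a positive multiple of the fundamental solution of $(-\Delta)^s$, and the repulsion weakens as $s$ grows. The question we answer is: for which $s$ must a local minimizer of $E$ have a density?

Carrillo, Delgadino and Mellet \cite{CDM} treated $0<s\le 1$. Under suitable assumptions on $W-V_s$, they proved that compactly supported local minimizers have a bounded density if $s=1$ and a H\"older continuous one if $s<1$. Their proof reduces the question to an obstacle problem for $(-\Delta)^s$. They left aside the case $s>1$, in which this obstacle problem is of higher order. For anisotropic kernels of Newtonian order, an $L^2$ density was recently obtained in \cite{BGX}.

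For $s>1$ the general results are much weaker. Balagu\'e, Carrillo, Laurent and Raoul \cite{BCLR} proved that every part of a local minimizer has dimension at least $N+2-2s$; see also the Morrey estimate in \cite{CP}. For the obstacle problem with $1<s<2$, Danielli, Haj Ali and Petrosyan \cite{DHP} proved that the solution is locally in $C^{1,1}$ and in $H^{1+s}$, which places $\mu$ in a Sobolev space of negative order. For radial external fields and $s\le3/2$, Chafa\"{\i}, Matzke, Saff, Vu and Womersley \cite{CMSVW} showed that the set of radii in the support has no isolated point. All these results allow $\mu$ to live on a fractal. Minimizers are known explicitly for special power laws \cite{CS,FM,Shu}. Carrillo and Shu \cite{CS} excluded fractal behavior for some power laws in dimension one, produced it for modified kernels, and asked whether it occurs for power-law-like potentials when $N\ge2$.

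The main result of this paper is that local minimizers are absolutely continuous for $1<s\le3/2$, and that this range cannot be enlarged. No symmetry, convexity or non-degeneracy is assumed. The result applies to all the power laws
\begin{equation}\label{eq:power}
W(x)=\frac{|x|^a}{a}-\frac{|x|^b}{b},\qquad 2-N<b\le 3-N,\quad a>b,
\end{equation}
and to Morse potentials in the plane, which lie exactly at the endpoint $s=3/2$. We also show that $\mu$ does not charge the boundary of its support, so the question of \cite{CS} has a negative answer in the range \eqref{eq:power}. Together with \cite{CDM}, this settles the problem for compactly supported local minimizers and smooth $W-V_s$: absolute continuity is guaranteed if and only if $s\le 3/2$.

Two related questions are not answered here. We do not determine the dimension of the singular part of $\mu$ when $s>3/2$, and we do not prove that the boundary of the support is smooth.

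Section 2 recalls the Euler--Lagrange conditions, and Section 3 contains the statements. Section 4 gives $C^{1,1}$ estimates at every scale. Section 5, the heart of the paper, studies the square root of the solution of the obstacle problem. The regularity of $\mu$ is proved in Section 6 and its optimality in Section 7. A Fourier multiplier estimate is deferred to the Appendix.

\section{Local minimizers \& Euler--Lagrange conditions}

For probability measures $\mu,\nu$, let
\[
d_\infty(\mu,\nu)=\inf_\pi\ \sup_{(x,y)\in\supp\pi}|x-y|,
\]
the infimum being over all probability measures $\pi$ with marginals $\mu$ and $\nu$.

\begin{definition}
A probability measure $\mu$ is an $\eps$-minimizer if $E[\mu]<\infty$ and $E[\mu]\le E[\nu]$ whenever $d_\infty(\mu,\nu)<\eps$.
\end{definition}

Global minimizers, and local minimizers for any Wasserstein distance, are $\eps$-minimizers. Minimality will be used only through the following result.

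\begin{proposition}[{\cite[Proposition 1]{BCLR}, \cite[Remark 2.3]{CDM}}]\label{prop:EL}
Assume {\rm(H1)} and let $\mu$ be an $\eps$-minimizer. For every $x_0\in\supp\mu$, we have $\psi(x_0)\le\psi(x)$ for a.e.\ $x\in B_\eps(x_0)$.
\end{proposition}

\section{Main results \& strategy}

Unless stated otherwise, $1<s<2$ and $b=2s-N$. In particular $b<2$. We describe the repulsion by differential inequalities:
\begin{enumerate}
\item[(H2)] $W\in C^4(\R^N\setminus\{0\})$, and there are $c_*,C_*>0$ such that for small $x\neq0$,
\[
|D^4W|\le C_*|x|^{b-4},\qquad \Delta W\le-c_*|x|^{b-2},\qquad \Delta^2W\le-c_*|x|^{b-4}.
\]
\end{enumerate}
The kernel $V_s$ satisfies (H2), because
\[
\Delta V_s=-(2s-2)|x|^{b-2},\qquad \Delta^2V_s=-(2s-2)(2-b)(4-2s)|x|^{b-4}.
\]
So does $W=V_s+W_a$ whenever $W_a\in C^4(\R^N\setminus\{0\})$ and $D^4W_a=o(|x|^{b-4})$ at the origin, since integration along rays then gives $D^2W_a=o(|x|^{b-2})$. At infinity we assume one of the following:
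\begin{enumerate}
\item[(H3a)] $\supp\mu$ is compact;
\item[(H3b)] $|D^kW(x)|\le C(1+W(x))$ for $|x|\ge1$ and $1\le k\le4$.
\end{enumerate}

\subsection{An obstacle problem}

We call $K:\R^N\to(-\infty,+\infty]$ an \emph{admissible kernel} if it is even, continuous with extended values, compactly supported, and satisfies (H2). Integrating along rays, we find that for all $x\ne0$,
\begin{equation}\label{eq:K}
\begin{gathered}
|K|+|\nabla K|+|D^2K|+|x||D^3K|+|x|^2|D^4K|\le C|x|^{b-2},\\
\Delta K\le C-c|x|^{b-2},\qquad \Delta^2K\le C-c|x|^{b-4}.
\end{gathered}
\end{equation}
Since $b-2>-N$ and points are removable for Sobolev functions when $N\geq2$, we have $K\in W^{2,1}(\R^N)$. Hence $K-C|x|^2$ is superharmonic. Writing $\avg_B$ for the mean over $B$, it follows that for every finite measure $\mu\ge0$,
\begin{equation}\label{eq:mean}
K*\mu(x)=\lim_{r\to0}\avg_{B_r(x)}K*\mu\qquad\text{for every }x\in\R^N .
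\end{equation}

Let $D$ be open and let $\mu\ge0$ be a finite measure. We say that $(u,\mu)$ solves the obstacle problem in $D$ if, for some admissible $K$ and some $Q\in C^4(D)$,
\begin{equation}\label{eq:OP}
u=K*\mu+Q\ge0\ \text{ in }D,\qquad u=0\ \text{ on }D\cap\supp\mu .
\end{equation}

\begin{proposition}\label{prop:OP}
Assume {\rm(H1)}, {\rm(H2)}, and {\rm(H3a)} or {\rm(H3b)}. If $\mu$ is an $\eps$-minimizer and $x_0\in\supp\mu$, then $(\psi-\psi(x_0),\mu)$ solves \eqref{eq:OP} in $B_\eps(x_0)$.
\end{proposition}

\begin{proof}
Take an even cutoff $0\le\chi\le1$, supported in $B_1$ and equal to $1$ near $0$. Put $K=\chi W$ and $W_1=W-K$. Under (H3a), clearly $W_1*\mu\in C^4(\R^N)$. Under (H3b), we have $|D^kW_1|\le C(1+W_1)$ everywhere for $k\le4$, so that
\[
1+W_1(x-y)\le e^{C|x-x_1|}\big(1+W_1(x_1-y)\big).
\]
Choosing $x_1$ with $\psi(x_1)<\infty$, we get $W_1*\mu\in C^4(\R^N)$ by dominated convergence. By \eqref{eq:mean} and Proposition \ref{prop:EL}, $\psi\ge\psi(x_0)$ everywhere in $B_\eps(x_0)$, and $\psi(x_0)$ is finite because $\psi\in L^1_{loc}$. At a point of $\supp\mu\cap B_\eps(x_0)$, the reverse inequality follows by exchanging the two points.
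\end{proof}

\subsection{Regularity of $\psi$ and $\mu$}

For $p\ge1$ and $\tau\ge0$, set
\[
\Theta_p(\tau)=\tau^{p/(2s-2)}\quad\text{if }1<s<\tfrac32,\qquad
\Theta_p(\tau)=\tau\log^p(e+\tau)\quad\text{if }s=\tfrac32 .
\]
We denote the usual Besov spaces by $B^\alpha_{1,1}$, and recall that $B^3_{1,1}\subset W^{3,1}$.

\begin{theorem}[Regularity for the obstacle problem]\label{thm:OP}
Let $1<s<2$ and let $(u,\mu)$ solve \eqref{eq:OP} in $D$.
\begin{enumerate}
\item[(i)] Locally in $D$, we have $u\in C^{1,1}\cap B^3_{1,1}$ and $\mu\in B^{3-2s}_{1,1}$.
\item[(ii)] If $s\le3/2$, then $\mu=\rho\,dx$ in $D$, and $\Theta_1(\rho)\in L^1_{loc}(D)$.
\item[(iii)] The absolutely continuous part of $\mu$ gives no mass to $D\cap\partial(\supp\mu)$.
\end{enumerate}
\end{theorem}

Since $\psi$ is $C^4$ away from $\supp\mu$, Proposition \ref{prop:OP} turns this into our main result.

\begin{theorem}[Regularity of local minimizers]\label{thm:main}
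Let $1<s\le3/2$. Assume {\rm(H1)}, {\rm(H2)}, and {\rm(H3a)} or {\rm(H3b)}, and let $\mu$ be an $\eps$-minimizer. Then $\mu=\rho\,dx$, where $\rho$ is locally in $B^{3-2s}_{1,1}$ and
\[
\rho\in L^{\frac1{2s-2}}_{loc}(\R^N)\quad\text{if }s<\tfrac32,\qquad
\rho\log(e+\rho)\in L^1_{loc}(\R^N)\quad\text{if }s=\tfrac32 .
\]
The potential $\psi$ is locally in $C^{1,1}\cap B^3_{1,1}$. Moreover $\mu(\partial(\supp\mu))=0$, so $\supp\mu$ is the closure of its interior.
\end{theorem}

The estimate $\psi\in W^{3,1}_{loc}$ is the counterpart of the $BV$ estimate for $\Delta\psi$ in the Newtonian case \cite[Theorem 3.6]{CDM}.

\begin{corollary}
Theorem \ref{thm:main} applies to every $\eps$-minimizer, compactly supported or not, for the power laws \eqref{eq:power}. When $N=2$, it also applies, with $s=3/2$, to the Morse potentials
\[
W(x)=C_Re^{-|x|/\ell_R}-C_Ae^{-|x|/\ell_A},\qquad C_R/\ell_R>C_A/\ell_A .
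\]
\end{corollary}

Indeed, after adding a constant these potentials satisfy (H1) and (H3b), and each is a positive multiple of $V_s$ plus a function $W_a$ with $D^4W_a=o(|x|^{b-4})$.

\begin{remark}
By \eqref{eq:mean} and the Frostman conditions, Theorem \ref{thm:OP} also applies to compactly supported equilibrium measures of $V_s$ in an arbitrary $C^4$ external field. These are therefore absolutely continuous for $1<s\le3/2$. The logarithmic kernel in $\R^3$ is an example.
\end{remark}

\subsection{Optimality}

\begin{theorem}[Optimality]\label{thm:sharp}
\begin{enumerate}
\item[(i)] Let $3/2<s<1+N/2$. There are constants $\lambda>0$, $\kappa$ and $\kappa'$ such that $W=V_s+\lambda|x|^4-\kappa|x|^2+\kappa'$ is nonnegative and the uniform measure on the unit sphere is a global minimizer of $E$.
\item[(ii)] Let $1<s\le3/2$. There is a solution of \eqref{eq:OP} in $\R^N$, with $K=V_s$ near the origin, $Q\in C^\infty$ and $\mu=\rho\,dx$ compactly supported, such that $\Theta_p(\rho)\notin L^1$ for every $p>1$.
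\end{enumerate}
\end{theorem}

Part (i) shows that the range in Theorem \ref{thm:main} is optimal. Spherical minimizers are a known phenomenon \cite{CMSVW,FM}, and we include a short proof that covers every $s$ in this range. Part (ii) shows that the integrability in Theorem \ref{thm:OP} is optimal. That example uses an external field, and we do not claim one without it.

\subsection{Strategy and notation}

Theorem \ref{thm:OP} is local, its hypotheses are invariant under translations and dilations, and there is nothing to prove away from the support. In Sections 4--6 we may therefore assume that \eqref{eq:OP} holds in $B_8$, with $Q\in C^4_c(\R^N)$ and $0\in S:=\supp\mu$. We write
\[
d(x)=\dist(x,S),\qquad M_t(x)=1+\int(|x-y|+t)^{b-4}\,d\mu(y),\qquad M=M_0 .
\]
The constants $c,C>0$ may depend on $N,s,K,Q$ and the mass of $\mu$, but not on points or scales. Note that $M_t\le M$, and that $M_t(x)\le CM_t(x')$ if $|x-x'|\le 4t$. By \eqref{eq:K},
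\begin{equation}\label{eq:off}
|D^4u|\le CM,\qquad \Delta^2u\le C-cM\qquad\text{in }\R^N\setminus S .
\end{equation}

Everything rests on the estimate
\begin{equation}\label{eq:key}
\int_{B_1\setminus S}M(x)\,d(x)\,dx<\infty .
\end{equation}
To see its meaning, suppose that $\mu$ is the surface measure of a sphere. Then $M\sim d^{\,2s-5}$, so \eqref{eq:key} holds exactly when $s>3/2$. We will deduce \eqref{eq:key} from the inequality $\Delta\sqrt u\ge-C$, which follows from the sign of $\Delta^2u$ in \eqref{eq:off}. The estimates of Section 4 then convert \eqref{eq:key} into three integrable derivatives of $u$, and hence $3-2s$ derivatives of $\mu$.

\section{$C^{1,1}$ estimates for the potential function}

We first split the kernel at a scale $t\in(0,1]$. Let $\chi$ be a cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. Let $\ell_t$ be the affine Taylor polynomial of $K$ at $te_1$, and set
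\[
k_t=\chi(\cdot/t)(K-\ell_t),\qquad n_t=k_t*\mu,\qquad f_t=u-n_t=(K-k_t)*\mu+Q .
\]
On the connected annulus $t/2\le|x|\le t$, we have $|D^j(K-\ell_t)|\le Ct^{b-j}$ for $0\le j\le4$. Hence $K-k_t\in C^4_c(\R^N)$, $|D^4(K-k_t)|\le C(|x|+t)^{b-4}$, and
\begin{equation}\label{eq:kt}
|D^2k_t|\le C|x|^{b-2}1_{B_t},\qquad \Delta k_t\le\big(Ct^{b-2}-c|x|^{b-2}\big)1_{B_t}.
\end{equation}
The minimum principle gives $k_t\ge-Ct^b$, and Poincar\'e's inequality gives $\|k_t\|_{L^1}\le Ct^{b+N}$. Since $t^b\mu(B_{4t}(x))\le Ct^4M_t(x)$, we obtain for every $x$
\begin{equation}\label{eq:split}
|D^4f_t(x)|\le CM_t(x),\qquad n_t(x)\ge-Ct^4M_t(x),\qquad \avg_{B_t(x)}|n_t|\le Ct^4M_t(x).
\end{equation}

The next lemma is a scale-invariant form of the classical $C^{1,1}$ argument for higher order obstacle problems \cite{Fre,CF,DHP}; compare also \cite{BCLR,CP}.

\begin{lemma}\label{lem:C11}
Let $x_0\in B_5$ and $0<t\le1$, and put
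\[
A=t^2M_t(x_0)+\sup_{B_{2t}(x_0)}|D^2f_t|,\qquad I(x)=\int_{B_t(x)}|x-z|^{b-2}\,d\mu(z).
\]
Then $I\le CA$ everywhere in $B_t(x_0)$, and $|D^2u|\le CA$ a.e.\ in $B_t(x_0)$.
\end{lemma}

\begin{proof}
Write $\Delta_rf(x)=2(N+2)r^{-2}\big(\avg_{B_r(x)}f-f(x)\big)$. By \eqref{eq:kt}, $\Delta_rk_t\le Ct^{b-2}$. As $r\to0$, $\Delta_rk_t$ tends to $\Delta k_t$ away from the origin and to $-\infty$ at the origin.

Let $y\in S\cap B_{2t}(x_0)$. Since $u(y)=0$ and $u\ge0$, for small $r$ we have
\[
0\le\Delta_ru(y)=\int\Delta_rk_t(y-z)\,d\mu(z)+\Delta_rf_t(y).
\]
Fatou's lemma and \eqref{eq:kt} give $cI(y)\le\Delta f_t(y)+Ct^{b-2}\mu(B_t(y))\le CA$.

Now let $x\in B_t(x_0)$ with $I(x)\ne0$, and let $y$ be a nearest point of $S$. Then $y\in B_{2t}(x_0)$, and $|y-z|\le2|x-z|$ for all $z\in S$. Therefore
\[
I(x)\le CI(y)+Ct^{b-2}\mu(B_{2t}(y))\le CA .
\]
Finally, $|D^2n_t|\le CI$ a.e.\ by \eqref{eq:kt}.
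\end{proof}

Taking $t=1$ and recalling \eqref{eq:mean}, we get
\begin{equation}\label{eq:C11}
u\in C^{1,1}(B_5),\qquad \mu(B_r(x))\le Cr^{2-b}\quad\text{for }x\in B_5,\ r>0 .
\end{equation}

We now measure the distance from $u$ to cubic polynomials by
\[
\omega(x,t)=\inf_{\deg T\le3}\avg_{B_{t/2}(x)}|u-T| .
\]
The bound $\omega\le Ct^4M_t$ is immediate from \eqref{eq:split}. It improves when the holes of $S$ are small.

\begin{lemma}\label{lem:osc}
For $x_0\in B_1$ and $0<t\le1$,
\[
\omega(x_0,t)\le Ct^{4-N}\int_{B_t(x_0)\setminus S}M\,\min\{1,d^2/t^2\}\,dx .
\]
\end{lemma}

\begin{proof}
Let $m=t^4M_t(x_0)$ and let $T$ be the cubic Taylor polynomial of $f_t$ at $x_0$. By \eqref{eq:split},
\[
|f_t-T|+t^2|D^2(f_t-T)|\le Cm\quad\text{in }B_{2t}(x_0),
\]
and so $\omega(x_0,t)\le Cm$. Also $m\le Ct^4M$ in $B_t(x_0)$. Let $\beta=\beta(N)\in(0,1/2)$ be a constant to be chosen. If $d>\beta t$ at some point of $B_t(x_0)$, then $d\ge\beta t/2$ on a fixed fraction of this ball, and the lemma follows.

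Suppose then that $d\le\beta t$ in $B_t(x_0)$, and put $P=\sup_{B_{2t}(x_0)}|T|$. Since $u\ge0$, we have $T_-\le|n_t|+Cm$, so $\avg_{B_t(x_0)}T_-\le Cm$. On $S\cap B_{2t}(x_0)$ we have $u=0$, so $T\le-n_t+Cm\le Cm$ there. Since $|\nabla T|\le C_NP/t$ in $B_{2t}(x_0)$, it follows that $T_+\le Cm+C_N\beta P$ in $B_t(x_0)$. All norms on cubic polynomials are equivalent, so
\[
P\le C_N\avg_{B_t(x_0)}|T|\le Cm+C'_N\beta P .
\]
For $\beta$ small this gives $P\le Cm$. Thus $|D^2f_t|\le Cm/t^2$ in $B_{2t}(x_0)$, and Lemma \ref{lem:C11} gives $|D^2u|\le Cm/t^2$ in $B_t(x_0)$. As $u$ and $\nabla u$ vanish on $S\cap B_5$, we conclude that $0\le u\le Cm\,d^2/t^2$ in $B_{t/2}(x_0)$. The lemma follows from $\omega(x_0,t)\le\avg_{B_{t/2}(x_0)}u$.
\end{proof}

\section{The square root of the solution}

Put
\[
v=\sqrt u,\qquad \Omega=\{u>0\},\qquad g=-\Delta v,\qquad \A=v\Delta+4\nabla v\cdot\nabla .
\]
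For any function $u$ that is $C^4$ in $\Omega$, we have
\[
\Delta^2u=2v\Delta^2v+8\nabla v\cdot\nabla\Delta v+2(\Delta v)^2+4|D^2v|^2\quad\text{in }\Omega .
\]
Since $|D^2v|^2\ge g^2/N$, this gives
\begin{equation}\label{eq:Ag}
\A g\ge\Big(1+\frac2N\Big)g^2-\frac12\Delta^2u .
\end{equation}
Inequalities of this type have been used to prove pointwise bounds for positive entire solutions of biharmonic equations by Fazly, Wei and Xu \cite{FWX} and by Ng\^o, Nguyen and Phan \cite{NNP}, and in conformal geometry by Gursky and Malchiodi \cite{GM}. Our difficulty is that $u$ vanishes on a set about which nothing is known. We handle it with a negative power of $v$. With $q=1+1/N$,
\begin{equation}\label{eq:Av}
\A v^{-q}=qv^{-q}g-q(3-q)v^{-q-1}|\nabla v|^2\le qv^{-q}g,\qquad \A v=4|\nabla v|^2-vg .
\end{equation}
The point is that $1<q<1+2/N$. The first inequality makes $v^{-q}$ dominate $g$ near the zero set, and the second lets \eqref{eq:Ag} absorb the error.

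\subsection{Subharmonicity}

\begin{proposition}\label{prop:sqrt}
The function $v$ is Lipschitz in $B_4$, and there is $C_0\geq1$ such that $\Delta v\ge-C_0$ in $\Omega\cap B_4$. Moreover $\Delta(v-\tau)_+\ge-C_0$ in $\mathcal D'(B_4)$ for every $\tau\ge0$.
\end{proposition}

\begin{proof}
Let $R=9/2$. Since $u\ge0$ and $u\in C^{1,1}(B_5)$, we have $|\nabla u|^2\le Cu$ in $B_R$. So $v$ is Lipschitz in $B_R$, and in $\Omega\cap B_R$
\[
|g|=\big||\nabla v|^2-\tfrac12\Delta u\big|/v\le C/v .
\]
The set $\Omega\cap B_R$ does not meet $S$, so $\Delta^2u\le C$ there by \eqref{eq:off}.

Let $\zeta=A(R^2-|x|^2)^{-2}$ with $A\ge1$. Then $\A\zeta\le C\zeta^2/A$. For $\delta>0$, consider
\[
\Phi=g-\delta v^{-q}-\zeta\quad\text{in }\Omega\cap B_R .
\]
Since $q>1$, the function $g-\delta v^{-q}$ is bounded above and tends to $-\infty$ as $v\to0$. Hence $\Phi\to-\infty$ at the boundary of $\Omega\cap B_R$. If $\Phi$ is positive somewhere, it has a positive interior maximum. At that point $g>\delta v^{-q}$ and $g>\zeta$, so \eqref{eq:Ag} and \eqref{eq:Av} give
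\[
0\ge\A\Phi\ge\Big(1+\frac2N-q\Big)g^2-C-\frac CA\zeta^2\ge\Big(\frac1N-\frac CA\Big)\zeta^2-C .
\]
As $\zeta\ge AR^{-4}$, this is impossible if $A$ is large, independently of $\delta$. Thus $\Phi\le0$, and letting $\delta\to0$ gives $g\le\zeta\le C_0$ in $\Omega\cap B_4$.

For $\tau>0$, the function $(v-\tau)_++C_0|x|^2/(2N)$ is a maximum of two subharmonic functions in $\Omega\cap B_4$. It equals $C_0|x|^2/(2N)$ near every zero of $v$. So it is subharmonic in $B_4$. The case $\tau=0$ follows by taking the limit.
\end{proof}

\subsection{Proof of the estimate \eqref{eq:key}}

In $\Omega\cap B_4$, define
\[
w=\Delta u+(2C_0+1)v,\qquad h=\sqrt w .
\]
Since $\Delta u\ge2v\Delta v\ge-2C_0v$, we have $v\le w\le C$. In particular $h$ is positive, bounded and $C^2$ in $\Omega\cap B_4$.

\medskip\noindent\emph{Step 1. We show that}
\begin{equation}\label{eq:step1}
\int_{\Omega\cap B_2}M\,\frac vh\,dx<\infty .
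\end{equation}
By \eqref{eq:off},
\[
2h\Delta h\le\Delta w\le-cM+C+C(\Delta v+C_0).
\]
Take $\eta\in C^\infty_c(B_4)$ with $0\le\eta\le1$ and $\eta=1$ on $B_2$. For $\tau>0$, the function $\varphi=\eta\,(v-\tau)_+$ has compact support in $\Omega\cap B_4$. By Proposition \ref{prop:sqrt}, $\Delta\varphi\ge-C$ as a distribution, uniformly in $\tau$. Since $0\le h\le C$, we get
\[
\int\varphi\,\Delta h\,dx=\langle\Delta\varphi,h\rangle\ge-C .
\]
Also $\varphi/h\le\eta\sqrt v\le C\eta$. Consequently
\[
c\int M\,\frac\varphi h\,dx\le C+C\int_\Omega\eta\,(\Delta v+C_0)\,dx\le C+C\int(v\Delta\eta+C_0\eta)\,dx\le C .
\]
In the second inequality we used that $\Delta v+C_0$ is a nonnegative measure on $B_4$. Letting $\tau\to0$ proves \eqref{eq:step1}.

\medskip\noindent\emph{Step 2. We replace $v/h$ by $d$.}
Let $x\in B_1\setminus S$, $r=d(x)/2\le1/2$ and $B=B_r(x)$. On $B$, the function $M$ is comparable to $M(x)$. By \eqref{eq:off}, there is a constant $L_0$ such that if $M(x)\ge L_0$, then
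\[
\Delta^2u\le-cM(x),\qquad|D^4u|\le CM(x)\qquad\text{in }B .
\]
Assume $M(x)\ge L_0$ and put $A=\sup_Bu$. Testing the first inequality with a bump function gives $r^4\le r^4M(x)\le CA$. By interpolation between $u$ and $D^4u$,
\[
r|\nabla u|+r^2|D^2u|\le C\big(A+r^4M(x)\big)\le CA\quad\text{in }B .
\]
Therefore $u\ge A/2$ on a subset of $B$ of measure at least $c|B|$. On this subset $w\le C(Ar^{-2}+\sqrt A)\le CAr^{-2}$, and so $v/h\ge cr$. With $F=1_\Omega Mv/h$, we have shown that
\[
M(x)\,d(x)\le C\avg_{B_{d(x)/2}(x)}F .
\]
If $z\in B_{d(x)/2}(x)$, then $|x-z|\le d(z)\le\frac32d(x)$. Integrating in $x$ and using Fubini's theorem,
\[
\int_{(B_1\setminus S)\cap\{M\ge L_0\}}M\,d\,dx\le C\int_{B_2}F\,dz<\infty .
\]
The set $\{M<L_0\}$ contributes a finite amount, so \eqref{eq:key} is proved.\qed

\subsection{Non-degeneracy}

A second use of \eqref{eq:Ag} shows that $u$ cannot be small where $\Delta^2u$ is very negative. The last step of the proof is Caffarelli's non-degeneracy argument \cite{Caf}.

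\begin{lemma}\label{lem:nondeg}
There is $L=L(N)$ with the following property. Let $u:B_2\to[0,1]$ be continuous, and $C^4$ in $\Omega=\{u>0\}$. If $\Delta\sqrt u\ge-1$ and $\Delta^2u\le-L$ in $\Omega$, then $u=0$ in $B_{1/4}$.
\end{lemma}

\begin{proof}
Let $A=80N$, $\zeta=A(2|x|^2-1)$ and $\Phi=g+v-\delta v^{-q}-\zeta$ with $\delta>0$. Since $g\le1$ and $v\le1$, the function $\Phi$ is negative on $\Omega\cap\partial B_1$ and tends to $-\infty$ as $v\to0$. Suppose that it has a positive maximum in $\Omega\cap B_1$. At that point $\delta v^{-q}\le A+2$, and \eqref{eq:Ag}, \eqref{eq:Av} give
\begin{align*}
0\ge\A\Phi&\ge\frac L2+4|\nabla v|^2-1-q(A+2)-\Delta\zeta-4|\nabla v||\nabla\zeta|\\
&\ge\frac L2-1-q(A+2)-4NA-16A^2 .
\end{align*}
This fails for $L$ large. Hence $\Phi\le0$ in $\Omega\cap B_1$, and letting $\delta\to0$ gives $\Delta v\ge-\zeta\ge40N$ in $\Omega\cap B_{1/2}$.

If $x_1\in\Omega\cap B_{1/4}$, then $v-20|x-x_1|^2$ is subharmonic in $\Omega\cap B_{1/4}(x_1)$, positive at $x_1$, and nonpositive on the boundary of that set. This contradicts the maximum principle.
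\end{proof}

\section{Regularity of $\mu$}

Let $(P_j)_{j\ge0}$ be the inhomogeneous Littlewood--Paley projections, so that $\|f\|_{B^\alpha_{1,1}}=\sum_j2^{\alpha j}\|P_jf\|_{L^1}$. Write $\delta_hf=f(\cdot+h)-f$. We use the standard fact \cite[\S2.5.12]{Tri} that $f\in L^1$ belongs to $B^3_{1,1}$ if and only if
\[
\int_{|h|<h_0}\|\delta_h^4f\|_{L^1}\,|h|^{-N-3}\,dh<\infty
\]
for some $h_0>0$. Fix $\eta\in C^\infty_c(B_{1/4})$, nonnegative and equal to $1$ near $0$, and put $\nu=\eta\mu$.

\subsection{Proof of Theorem \ref{thm:OP} (i)}

The $C^{1,1}$ bound is \eqref{eq:C11}. Let $0<|h|<1/64$ and $t=16|h|$. Since $\delta_h^4$ annihilates cubic polynomials, $\avg_{B_{t/4}(x)}|\delta_h^4u|\le C\omega(x,t)$. Integrating over $x\in B_{3/4}$ and using Lemma \ref{lem:osc},
\[
\|\delta_h^4u\|_{L^1(B_{1/2})}\le Ct^4\int_{B_1\setminus S}M\min\{1,d^2/t^2\}\,dx .
\]
Now $\int_0^\infty\min\{1,d^2/t^2\}\,dt=2d$. So \eqref{eq:key} yields
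\begin{equation}\label{eq:besov}
\int_{|h|<1/64}\|\delta_h^4u\|_{L^1(B_{1/2})}\,|h|^{-N-3}\,dh\le C\int_{B_1\setminus S}M\,d\,dx<\infty .
\end{equation}

To localize, we use an elementary estimate. Suppose that $G$ is supported in a fixed ball and satisfies $|G|+|x||\nabla G|\le C|x|^{b-2}$ for $x\neq0$. Splitting the integral at $|x|=2|h|$ gives
\begin{equation}\label{eq:G}
\|\delta_hG\|_{L^1}\le C|h|^{s-1}\qquad\text{for }|h|\le1 .
\end{equation}
With $G=D^2K$, this shows that $\|\delta_h^3u\|_{L^1}\le C|h|^{1+s}$. The Leibniz rule for differences and \eqref{eq:C11} then give
\[
\|\delta_h^4(\eta u)\|_{L^1}\le C\|\delta_h^4u\|_{L^1(B_{1/2})}+C|h|^{2+s}.
\]
Since $s>1$, \eqref{eq:besov} implies $\eta u\in B^3_{1,1}$.

Next, write
\[
K*\nu=\eta u-\eta Q+\int R_y\,d\mu(y),\qquad R_y(x)=K(x-y)\big(\eta(y)-\eta(x)\big).
\]
By \eqref{eq:K}, we have $|D^jR_y|\le C|x-y|^{b-2}$ for $j\le3$ and $|D^4R_y|\le C|x-y|^{b-3}$. So $R_y\in W^{3,1}$, and \eqref{eq:G} gives $\|\delta_h^4R_y\|_{L^1}\le C|h|^{2+s}$. Thus $R_y$ is bounded in $B^3_{1,1}$ uniformly in $y$, and $K*\nu\in B^3_{1,1}$. By Lemma \ref{lem:inverse} in the Appendix,
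\begin{equation}\label{eq:nu}
\sum_{j\ge0}2^{(3-2s)j}\|P_j\nu\|_{L^1}<\infty .
\end{equation}
This proves (i).\qed

\subsection{Proof of Theorem \ref{thm:OP} (ii)}

If $s\le3/2$, then \eqref{eq:nu} shows that $\nu=\sum_jP_j\nu$ converges in $L^1$. Hence $\nu$ is absolutely continuous, and we identify it with its density.

Suppose that $s<3/2$. We interpolate pointwise, following Hedberg \cite{Hed}. By \eqref{eq:C11}, $\nu(B_r(x))\le Cr^{N+2-2s}$ for all $x$ and $r$, so $\|P_j\nu\|_{L^\infty}\le C2^{(2s-2)j}$. The function $H=\sum_j2^{(3-2s)j}|P_j\nu|$ is integrable by \eqref{eq:nu}, and for every integer $J\ge0$,
\[
\nu\le C2^{(2s-2)J}+2^{-(3-2s)J}H\quad\text{a.e.}
\]
Choosing $2^J$ comparable to $1+H(x)$ gives $\nu\le C(1+H)^{2s-2}$. As $\nu$ has compact support, $\nu\in L^{1/(2s-2)}$.

Suppose that $s=3/2$. Let $\phi\in C_c^\infty$ be nonnegative, with integral $1$ and $\phi(0)>0$, and put $\phi_k=2^{kN}\phi(2^k\cdot)$. The function $\phi_{k+1}-\phi_k$ is smooth at scale $2^{-k}$ and has mean zero, so
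\[
\|(\phi_{k+1}-\phi_k)*P_j\nu\|_{L^1}\le C2^{-|j-k|}\|P_j\nu\|_{L^1}.
\]
Summing over $j,k\ge0$ and using \eqref{eq:nu}, we find that $\sup_{k\ge0}\phi_k*\nu\in L^1$. Since $\nu\ge0$, its Hardy--Littlewood maximal function is therefore locally integrable. By Stein's theorem \cite{Ste}, a compactly supported integrable function with this property belongs to $L\log L$.\qed

\subsection{Proof of Theorem \ref{thm:OP} (iii)}

Almost every point $y\in B_1$, with respect to the absolutely continuous part of $\mu$, is a Lebesgue density point of $S$ and satisfies $\liminf_{r\to0}r^{-N}\mu(B_r(y))>0$. We show that such a point is interior to $S$.

Since $b-4<-N$, we have $M(y)=\infty$. As $M$ is lower semicontinuous, \eqref{eq:off} gives
\begin{equation}\label{eq:minusinf}
\Delta^2u(x)\to-\infty\qquad\text{as }x\to y,\ x\notin S .
\end{equation}
Put $a(r)=r^{-2}\sup_{B_r(y)}v$ and $\theta(r)=|B_r(y)\setminus S|/|B_r|$. By Proposition \ref{prop:sqrt}, $v(x)\le\avg_{B_r(x)}v+C_0r^2$ for $x\in B_r(y)$ and small $r$. Since $v=0$ on $S$, it follows that
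\[
a(r)\le2^{N+2}\theta(2r)\,a(2r)+C_0 .
\]
As $\theta(r)\to0$, iteration gives $\limsup_{r\to0}a(r)\le2C_0$. Hence, for small $r$, the function
\[
\tilde u(x)=\frac{u(y+rx)}{(12C_0r^2)^2}
\]
is at most $1$ in $B_2$, and satisfies $\Delta\sqrt{\tilde u}\ge-1$ where it is positive. By \eqref{eq:minusinf}, it also satisfies $\Delta^2\tilde u\le-L$ there. Lemma \ref{lem:nondeg} shows that $u=0$ near $y$. By \eqref{eq:minusinf} again, a neighborhood of $y$ is contained in $S$.\qed

\section{Optimality: proof of Theorem \ref{thm:sharp}}

Let $\sigma_r$ be the uniform probability measure on $\partial B_r$.

\subsection{The threshold $s=3/2$}

Let $3-N<b<2$. Since $|D^2V_s|\le C|x|^{b-2}$ and $b-2>1-N$, the radial function $U=V_s*\sigma_1$ is $C^2$. It grows at most quadratically. Denoting radial derivatives by a prime, the function
\[
\tilde U(x)=U(x)-U(e_1)-\tfrac12U'(e_1)(|x|^2-1)
\]
therefore satisfies $|\tilde U|\le\lambda(|x|^2-1)^2$ for some $\lambda>0$. Take $\kappa=\lambda(4+4/N)+\frac12U'(e_1)$, and take $\kappa'$ so large that $W\ge0$. Since
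\[
|x|^4*\sigma_1=|x|^4+(2+4/N)|x|^2+1,\qquad|x|^2*\sigma_1=|x|^2+1,
\]
we get $W*\sigma_1=\tilde U+\lambda(|x|^2-1)^2+\text{const}$. So $W*\sigma_1$ attains its minimum on the unit sphere.

A competitor $\nu$ of finite energy has a finite fourth moment, and we may translate it to have mean zero. With $\xi=\nu-\sigma_1$,
\[
E[\nu]-E[\sigma_1]=\int W*\sigma_1\,d\xi+\frac12\iint W(x-y)\,d\xi(x)\,d\xi(y).
\]
The first term is nonnegative. For the second we argue as in \cite{Lop}. The measure $\xi$ has zero mass and zero first moment. Hence the constant and quadratic parts of $W$ contribute nothing, and
\[
\iint|x-y|^4\,d\xi\,d\xi=2\Big(\int|x|^2\,d\xi\Big)^2+4\Big|\int x\otimes x\,d\xi\Big|^2\ge0 .
\]
The contribution of $V_s$ is nonnegative because $V_s$ is conditionally positive definite for $-N<b<2$. This proves (i).\qed

\subsection{The integrability exponent}

Let $1<s\le3/2$. We construct thin shells and then superpose them.

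\medskip\noindent\emph{Step 1. Thin shells.}
For $r,r'\in[1/2,2]$, let $k(r,r')=V_s*\sigma_{r'}(re_1)$. We have $\sigma_{r'}(B_t(x))\le Ct^{N-1}$, together with $|\nabla V_s|+|x||D^2V_s|\le C|x|^{b-1}$. It follows that $k$ is symmetric and continuous, and that $\partial_rk$ is bounded and has modulus of continuity $C\varpi$ in $r$, where
\[
\varpi(h)=h^{2s-2}\quad\text{if }s<\tfrac32,\qquad\varpi(h)=h\log(e/h)\quad\text{if }s=\tfrac32 .
\]
For small $m>0$, let $\pi_m$ minimize $\frac m2\iint k\,d\pi\,d\pi+\int(r-1)^2\,d\pi$ among probability measures on $[1/2,2]$. Put $\mu_m=m\int\sigma_r\,d\pi_m(r)$. The Euler--Lagrange conditions say that, for a constant $c_m$ with $|c_m|\le C$,
\[
u_m:=V_s*\mu_m+(|x|-1)^2-c_m\ge0\quad\text{for }\tfrac12\le|x|\le2,
\]
with equality on $\supp\mu_m$. Comparing with $|x|=1$ shows that $\supp\pi_m$ lies within $C\sqrt m$ of $1$. By Theorem \ref{thm:OP}, $\mu_m=\rho_m\,dx$, so the diameter $h$ of $\supp\pi_m$ is positive. The radial derivative of $u_m$ vanishes at both extreme points of $\supp\pi_m$. Subtracting the two equations gives $2h\le Cm\,\varpi(h)$, that is,
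\[
h\le Cm^{1/(3-2s)}\quad\text{if }s<\tfrac32,\qquad h\le Ce^{-c/m}\quad\text{if }s=\tfrac32 .
\]
The function $\rho_m$ has mass $m$ and is supported in a shell of volume at most $Ch$. For fixed $\lambda>0$ and $p>1$, Jensen's inequality bounds $\int\Theta_p(\lambda\rho_m)$ from below by $c\,m^{(1-p)/(3-2s)}$ if $s<3/2$, and by $c\,m^{1-p}$ if $s=3/2$. In both cases
\begin{equation}\label{eq:blow}
\int\Theta_p(\lambda\rho_m)\,dx\to\infty\qquad\text{as }m\to0 .
\end{equation}

\medskip\noindent\emph{Step 2. Superposition.}
Let $\chi\ge0$ be a cutoff supported in $\{1/2<|x|<2\}$ and equal to $1$ on $\{3/4\le|x|\le3/2\}$. Then $\chi u_m=V_s*\mu_m+Q_m$, where
\[
Q_m=\chi\big((|x|-1)^2-c_m\big)-(1-\chi)\,V_s*\mu_m .
\]
Every derivative of $Q_m$ is locally bounded, uniformly for small $m$. For $j\ge1$, let $r_j=4^{-j}/8$ and $Y_j(x)=(x-4^{-j}e_1)/r_j$. The balls $Y_j^{-1}(B_2)$ are disjoint and accumulate only at the origin, which lies in none of them. Define
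\[
u=\sum_j\eps_j\,(\chi u_{m_j})\circ Y_j,\qquad\rho=\sum_j\eps_jr_j^{-2s}\rho_{m_j}\circ Y_j .
\]
By scaling,
\[
u=V_s*\rho+Q,\qquad Q=\sum_j\eps_j\,(Q_{m_j}\circ Y_j+\gamma_j),
\]
where $\gamma_j=m_j\log r_j$ if $b=0$ and $\gamma_j=0$ otherwise.

First choose $\eps_j>0$ so small that, whatever the small numbers $m_j$, the $j$-th term of $\rho$ has mass at most $2^{-j}$ and the $j$-th term of $Q$ has $C^j(B_j)$ norm at most $2^{-j}$. Then $\rho\in L^1$ and $Q\in C^\infty$. Also $u\ge0$, and $u=0$ on $\supp\rho$. After truncating $V_s$ and absorbing the smooth remainder into $Q$, we have a solution of \eqref{eq:OP}.

Next use \eqref{eq:blow} to choose $m_j$ so that the integral of $\Theta_{1+1/j}$ of the $j$-th term of $\rho$ is at least $j$. Since $\Theta_p\ge\Theta_{1+1/j}-1$ when $p\ge1+1/j$, we get $\int\Theta_p(\rho)=\infty$ for every $p>1$. This proves (ii).\qed

\appendix
\section{Inversion of the kernel}

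\begin{lemma}\label{lem:inverse}
Let $K$ be an admissible kernel. There are $j_0$ and $C$ such that, for every compactly supported finite measure $\nu$ and every $j\ge j_0$,
\[
\|P_j\nu\|_{L^1}\le C2^{2sj}\|P_j(K*\nu)\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $\gamma=4-2s\in(0,2)$, so that $b-4=-N-\gamma$. For $z\ne0$, set
\[
J(z)=\max\{-\Delta^2K(z),\,c_*|z|^{-N-\gamma}\},\qquad G=J+\Delta^2K .
\]
By (H2), $G$ vanishes near the origin, and so $G\in L^1$. Apply Green's identity to $\Delta K$ and $\cos(z\cdot\xi)-1$ in $\{|z|>r\}$. The boundary terms are $O(r^{2s-2})$, so letting $r\to0$ gives
\begin{equation}\label{eq:symbol}
|\xi|^4\widehat K(\xi)=\Lambda(\xi)+\widehat G(\xi)-\widehat G(0),\qquad\Lambda(\xi)=\int\big(1-\cos(z\cdot\xi)\big)J(z)\,dz .
\end{equation}
Write $\Lambda=c'|\xi|^\gamma+\Lambda_1$, where $c'>0$ and $\Lambda_1$ is defined like $\Lambda$ with the nonnegative even kernel $J-c_*|z|^{-N-\gamma}$. By the L\'evy--Khintchine theorem, $e^{-\tau\Lambda_1}$ is the Fourier transform of a probability measure for every $\tau>0$. It is therefore a multiplier of norm $1$ on $L^1$.

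Let $f=P_j\nu$ with $j\ge1$. On functions with frequencies $|\xi|\sim2^j$, the multiplier $e^{-c'\tau|\xi|^\gamma}$ has $L^1$ operator norm at most $Ce^{-c\tau2^{\gamma j}}$. Since $f=\int_0^\infty e^{-\tau\Lambda(D)}\Lambda(D)f\,d\tau$, we obtain from \eqref{eq:symbol} and Bernstein's inequality
\[
\|f\|_{L^1}\le C2^{-\gamma j}\|\Lambda(D)f\|_{L^1}\le C2^{(4-\gamma)j}\|K*f\|_{L^1}+C2^{-\gamma j}\|f\|_{L^1}.
\]
For large $j$ the last term is absorbed on the left, and $4-\gamma=2s$.
\end{proof}

\end{document}
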